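\documentclass[11pt, a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand\Aff{\mathbb{A}}
\newcommand\GG{\mathbb{G}}
\newcommand\Gm{\mathbb{G}_{\mathrm m}}
\newcommand\PP{\mathbb{P}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\Oct{\mathbb{O}}
\newcommand\TT{\mathcal{T}}
\newcommand\VV{\mathcal{V}}
\newcommand\Pairs{\mathcal{P}}
\newcommand\kb{{\bar k}}
\newcommand\Ad{\mathbf{A}_k}
\newcommand\Esix{\mathbf{E}_6}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gr}{Gr}
\newcommand\Brnr{\Br_{\mathrm{nr}}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

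\begin{document}

\title[Universal torsors and weak approximation]
{Universal torsors of cubic surfaces\\and weak approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $S$ be a smooth cubic surface over a number field. We prove that every
universal torsor over $S$ with a rational point satisfies weak approximation.
The proof uses the fivefold $M$ of embeddings of the torsor into the cone over
the Cayley plane: we show that $\Sym^2M$ is birational to the variety of
secant lines of the torsor, modulo the N\'eron--Severi torus.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:introduction}

Let $S$ be a smooth Del Pezzo surface over a number field $k$. Its
\emph{N\'eron--Severi torus} $T$ has character group $\Pic(S_\kb)$. The descent
theory of Colliot-Th\'el\`ene and Sansuc \cite{CTS87} reduces the conjectural
density of $S(k)$ in the Brauer--Manin set $S(\Ad)^{\Br}$ to two statements
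about the \emph{universal torsors} $\TT\to S$ under $T$. They should satisfy
the Hasse principle, and those with a rational point should satisfy weak
approximation. This paper proves the second statement for cubic surfaces.

Colliot-Th\'el\`ene and Sansuc also asked whether a universal torsor with a
rational point is rational \cite[Section~2.8]{CTS87}. This would imply weak
approximation. Table~\ref{tab:status} shows where the two questions stand.

\begin{table}[ht]
\centering
\begin{tabular}{|c||c|c|c|}
\hline
degree of $S$ & $\ge 4$ & $3$ & $\le 2$\\
\hline\hline
rationality & yes & open & not always\\
\hline
weak approximation & yes & Theorem~\ref{thm:main} & open\\
\hline
\end{tabular}
\medskip
\caption{Universal torsors with a rational point: rationality over fields of
characteristic $0$, weak approximation over number fields.}
\label{tab:status}
\end{table}

The descent program was carried out for Ch\^atelet surfaces in \cite{CTSSD}.
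Salberger and Skorobogatov \cite{SaSk} proved density in the Brauer--Manin set
for quartic Del Pezzo surfaces with a rational point, and hence for cubic
surfaces with a rational line. Rationality of the torsors in degree $4$ is a
recent theorem of Tschinkel and Zhang \cite{TZ}, and the counterexamples in
degrees $1$ and $2$ are due to Scavia, Tschinkel and Zhang \cite{STZ}. For an
arbitrary smooth cubic surface with a rational point, Swinnerton-Dyer
\cite{SD01} proved weak approximation outside a finite set of places. He had
shown earlier that some places may have to be omitted \cite{SD62}.

We need no assumption on the Galois action on the $27$ lines or on the
reduction of the surface.

\begin{theorem}\label{thm:main}
Let $S$ be a smooth cubic surface over a number field $k$, and let $\TT$ be a
universal torsor over $S$ with $\TT(k)\ne\emptyset$. Then $\TT(k)$ is dense in
$\prod_v\TT(k_v)$, where $v$ runs through all places of $k$.
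\end{theorem}

To state the consequences for $S$, fix such a torsor; one exists whenever
$S(k)\neq\emptyset$. Taking fibres gives locally constant maps
$\theta_v\colon S(k_v)\to H^1(k_v,T)$, which vanish at the places of good
reduction. By local duality, the fibres of $\theta_v$ are the Brauer
equivalence classes of $S_{k_v}$. Put
\[\theta=(\theta_v)\colon S(\Ad)\to\bigoplus_vH^1(k_v,T).\]

\begin{corollary}\label{cor:main}
Let $S$ be a smooth cubic surface over a number field $k$ with
$S(k)\ne\emptyset$.
\begin{enumerate}
\item An adelic point lies in the closure of $S(k)$ if and only if there is a
rational point to which it is Brauer equivalent at every place.
\item The set $\theta(S(k))$ is a finite group containing
$2\,\theta(S(\Ad)^{\Br})$.
\item Let $\Sigma_2$ be the finite set of places $v$ at which $\theta_v$ takes
a value of even order. Every point of $S(\Ad)^{\Br}$ can be approximated by
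rational points at the places outside $\Sigma_2$. In particular, $S(k)$ is
dense in $S(\Ad)^{\Br}$ if $\Sigma_2$ is empty.
\end{enumerate}
\end{corollary}

The proof rests on the link between cubic surfaces and the group of type
$\Esix$. Batyrev conjectured, and Derenthal \cite{Der} proved, that after
rescaling its $27$ Cox coordinates a universal torsor lies in the affine cone
$H\subset\Aff^{27}$ over the Cayley plane. Serganova and Skorobogatov gave a
uniform proof \cite{SeSk07} and treated non-split surfaces \cite{SeSk10}.
Derenthal found that the admissible rescalings depend on $12$ parameters. We
use this whole family.

Let $Y\subset\TT$ be the preimage of the complement of the lines. With
coordinatewise multiplication in $\Aff^{27}$, put
\[Z:=\{z\mid zY\subset H\},\qquad M:=Z^\times/T,\]
where $Z^\times\subset Z$ is the open set on which no coordinate vanishes. Then
$\dim M=5$. Let $\Pairs$ be the quotient of $Y\times Y$ by the action
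$(t,c)(p,q)=(tp,ctq)$ of $T\times\Gm$ and by the exchange of $p$ and $q$. It has
dimension $10$.

\begin{theorem}\label{thm:secants}
Let $\TT$ be a universal torsor over a smooth cubic surface over a field $k$ of
characteristic $0$. For general $p,q\in Y$, there are exactly two points
$[z]\in M$ such that the span of $zp$ and $zq$ lies in $H$. This defines a
birational map $\Pairs\dashrightarrow\Sym^2M$ over $k$.
\end{theorem}

It follows that $\TT$ is a rational retract of a $T$-torsor over $\Sym^2M$.
Descent reduces the arithmetic of the latter to that of twisted forms of $Z$
over quadratic extensions of $k$. Up to a quadric bundle, these forms are
fibred in flag varieties over a Cayley plane, and the fibration method applies.

\begin{remark}
We do not prove that $\TT$ is rational, nor that universal torsors satisfy the
Hasse principle. By Theorem~\ref{thm:main}, the density of $S(k)$ in
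$S(\Ad)^{\Br}$ would follow from the latter.
\end{remark}

Sections~\ref{sec:torsors} and~\ref{sec:homogeneous} collect standard facts on
universal torsors and on $H$. Section~\ref{sec:rescalings} describes $Z$.
Theorem~\ref{thm:secants} is proved in Section~\ref{sec:secants}, and the
twisted forms of $Z$ are treated in Section~\ref{sec:hasse}. In
Section~\ref{sec:approximation} we deduce Theorem~\ref{thm:main} and
Corollary~\ref{cor:main}.

\section{Universal torsors of cubic surfaces}\label{sec:torsors}

Let $k$ have characteristic $0$, and let $f\colon\TT\to S$ be a universal
torsor over a smooth cubic surface. Let $\Aff$ be the affine space with one
coordinate for each line of $S_\kb$, the Galois group permuting the
coordinates. It is a ring under coordinatewise multiplication. Its unit group
$\GG$ contains $T$, because the lines generate $\Pic(S_\kb)$, and $T$ contains
the scalars.

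For each line $\ell$, choose a function on $\TT_\kb$ with divisor
$f^{-1}(\ell)$. By Hilbert's Theorem~90 we can do this compatibly with the
Galois action. We get a $T$-equivariant map $\TT\to\Aff$, which embeds $Y$ into
$\GG$; see \cite{BP,Der}.

A \emph{sixer} $\sigma=\{E_1,\dots,E_6\}$ is a set of six skew lines. There are
$72$ sixers, and each line belongs to $16$ of them. Any two sixers are joined by
a chain in which consecutive members share three lines, corresponding to
standard quadratic transformations.

Contracting $\sigma$ gives six points of $\PP^2$, represented by
$P_1,\dots,P_6\in\kb^3$. No three are collinear, and they do not lie on a
conic. Put $l_{ij}(x):=\det(P_i,P_j,x)$, and let $C_i(x)$ be an equation of the
conic through the $P_j$ with $j\ne i$. We write the coordinates of $\Aff_\kb$ as
$(\eta_i,m_{ij},\lambda_i)$; they correspond to $E_i$ and to the transforms of
$l_{ij}=0$ and $C_i=0$. Up to constant factors in the coordinates, $Y_\kb$ is
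parametrized by
\begin{equation}\label{eq:Y}
(\eta,x)\longmapsto
\Bigl(\eta_i,\ \frac{l_{ij}(x)}{\eta_i\eta_j},\
\frac{\eta_i\,C_i(x)}{\eta_1\cdots\eta_6}\Bigr),
\end{equation}
where $\eta\in\Gm^6$ and all $l_{ij}(x),C_i(x)$ are non-zero. The torus
$T_\kb=\Gm^6\times\Gm$ acts by scaling $\eta$ and $x$.

For $x,y\in S$, let $x\circ y$ be the third point of $S$ on the line through $x$
and $y$. The map $\theta_k\colon S(k)\to H^1(k,T)$ given by $\TT$ extends to a
homomorphism on the Chow group of zero-cycles \cite[Proposition~12]{CTS77}.
Hence
\begin{equation}\label{eq:third}
\theta_k(x\circ y)=\kappa_0-\theta_k(x)-\theta_k(y),
\end{equation}
where $\kappa_0$ is its value on a line section. The same holds over every
extension of $k$.

\begin{lemma}\label{lem:dense}
If $\TT(k)\ne\emptyset$, then $\TT(k)$ is Zariski dense in $\TT$.
\end{lemma}

\begin{proof}
Choose $x_0\in S(k)$ with $\theta_k(x_0)=0$. There is a dominant rational map
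$\Aff^n_k\dashrightarrow S$ \cite{Kol}. It is defined outside codimension two, so
the pull-back of $\TT$ is constant. Thus $\theta_k$ takes a constant value on a
Zariski dense subset of $S(k)$. Let $x_1$ be a point of this subset. By
\eqref{eq:third}, the birational map $x\mapsto x_1\circ(x_0\circ x)$ carries the
subset to a dense set on which $\theta_k=0$. Finally, $T(k)$ is dense in $T$.
\end{proof}

\section{Homogeneous spaces}\label{sec:homogeneous}

Let $J$ be a $27$-dimensional representation of the split simply connected
group $G$ of type $\Esix$, with its invariant cubic form. Polarizing the gradient
of this form gives a symmetric bilinear map $\times\colon J\times J\to J^*$. The
cone over the Cayley plane is
\[H=\{w\in J\mid w\times w=0\}.\]
We call $w,w'\in H$ \emph{collinear} if $w\times w'=0$, that is, if their span
lies in $H$.

The Galois action on the lines is a homomorphism to the Weyl group. By the
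theorem of Gille and Raghunathan \cite{Gil,Rag}, it lifts to a cocycle with
values in the normalizer of the split maximal torus. As in \cite{SeSk10}, we
twist by this cocycle and identify the resulting form of $J$ with $\Aff$. Then
$H\subset\Aff$ is defined over $k$, the weight spaces are the coordinate axes,
and $T$ is generated by the scalars and a maximal torus.

We need three classical descriptions of $H$ over an algebraically closed field.
They can be read off from the Albert algebra; see \cite{SV}, and also
\cite{SeSk07,SeSk10} for the first.

\medskip

(H1) A line $\ell$ gives a decomposition $J=J_1\oplus J_{16}\oplus J_{10}$,
corresponding to $\ell$, the lines skew to $\ell$, and the lines meeting $\ell$.
We have
\[H\cap\{w_\ell=1\}=\{(1,\psi,\gamma(\psi))\mid\psi\in J_{16}\},\]
where the quadratic map $\gamma$ defines the cone $\Sigma$ over the spinor
tenfold. For two such points, the ideal of $w\times w'$ is the ideal of
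$\gamma(\psi-\psi')$. The cone $\Sigma$ is factorial of dimension $11$ and smooth
outside its vertex. The intersection $\PP(H\cap J_{10})$ is a quadric of
dimension $8$.

\medskip

(H2) Given a sixer, we view $\eta,\lambda$ as vectors and $m$ as a
skew-symmetric matrix. Up to constant factors in the coordinates, the cubic form
is $\Pf(m)-m(\eta,\lambda)$, and $H$ is defined by
\[m\eta=0,\qquad m^\sharp=\eta\wedge\lambda,\qquad m\lambda=0.\]
Here $m^\sharp$ is the gradient of the Pfaffian, so that
$m\,m^\sharp=\pm\Pf(m)\cdot\mathrm{id}$.

\medskip

(H3) Let $B\subset\PP(J^*)$ be the dual Cayley plane; it has dimension $16$. A
point $r\in B$ determines a $10$-dimensional subspace $V_r\subset J$ with a
non-degenerate symmetric form $b_r$ such that $v\times v'=b_r(v,v')\,r$ on $V_r$.
Put $Q_r:=\PP(H\cap V_r)$. Two non-collinear points $w,w'$ of $H$ lie on exactly
one $Q_r$, namely for $r=[w\times w']$. The $Q_r$ through a point of $\PP(H)$
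are parametrized by a smooth quadric of dimension $8$, and those containing a
line by $\PP^4$.

Let $r,r'\in B$ be non-collinear, and let $\Oct$ be the octonions, with norm $n$.
The Peirce decomposition gives coordinates $(a,\xi,b)$ on $V_r$ and
$(a',\xi',b')$ on $V_{r'}$, with $\xi,\xi'\in\Oct$, which have the following
properties. The quadratic forms are $ab-n(\xi)$ and $a'b'-n(\xi')$. The
intersection $V_r\cap V_{r'}$ is spanned by $o=(1,0,0)$. For $v\in V_r$ and
$v'\in V_{r'}$, the components of $v\times v'$ are, up to sign,
\begin{equation}\label{eq:peirce}
bb',\quad ab',\quad a'b,\quad b'\xi,\quad b\xi',\quad \bar\xi\xi'.
\end{equation}

\section{Rescalings}\label{sec:rescalings}

We give $Z\subset\Aff$ the scheme structure defined by the equations
$zy\times zy=0$ for $y\in Y(\kb)$. It is defined over $k$ and stable under $T$.
In the rest of this section we work over $\kb$.

Serganova and Skorobogatov \cite[Section~2]{SeSk10} observed that $Z^\times$ is
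an intersection of two translates of $H$, and parametrized it by the spinor
cone. We need the following more precise form of these facts.

\begin{lemma}\label{lem:node}
Let $p_0\in Y$ be such that the tangent plane section $C$ of $S$ at $f(p_0)$ is
an irreducible nodal cubic, as holds for general $p_0$. There is $t\in T$, on
which no root takes the value $1$, such that
\[p_0Z=\{w\in H\mid w\times tw=0\}\]
as schemes.
\end{lemma}

\begin{proof}
Every line has degree one on $C$. Hence the normalization $\PP^1\to C$ lifts to
a map $\Aff^2\setminus\{0\}\to\TT$ whose $27$ coordinates are linear forms. Let
$(1,0)$ and $(0,1)$ lie over the node. After translating by $T$, the map is
$(a,b)\mapsto p_0(a+bt)$ for some $t\in T$. Skew lines $\ell,\ell'$ meet $C$ in
different points, so $t_\ell\ne t_{\ell'}$. Every root is a difference of skew
lines.

As a function of $y$, the component of $zy\times zy$ indexed by $\ell$ is a
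section of the conic class $-K_S-\ell$. Restriction of such sections to $C$ is
injective. So $Z$ is defined by the vanishing of $w(a+bt)\times w(a+bt)$ for all
$a,b$, where $w=p_0z$. Since $t$ preserves the ideal of $H$, the claim follows.
\end{proof}

\begin{proposition}\label{prop:Z}
The scheme $X:=\PP(Z)$ is integral and normal of dimension $11$, and smooth
outside the coordinate points. The $27$ coordinates cut out distinct prime
divisors, and $\Cl(X)$ is generated by the hyperplane class $h$. The smooth
locus of $Z$ has trivial Picard group and only constant units.
\end{proposition}

\begin{proof}
We replace $Z$ by $p_0Z$. By (H1) and Lemma~\ref{lem:node}, the invertible
diagonal map $\psi\mapsto(1-t/t_\ell)\psi$ identifies the chart
$X_\ell=\{w_\ell\ne0\}$ with $\Sigma$. The charts of skew lines overlap, and the
graph of skew pairs is connected. This gives the first assertion.

Every component of $\{w_\ell=0\}$ has dimension $10$. It is therefore not
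contained in $\PP(H\cap J_{10})$, and meets $X_{\ell'}$ for some $\ell'$ skew to
$\ell$. In this chart $w_\ell$ is a linear form on the factorial cone $\Sigma$,
so it defines a prime divisor, on which no other coordinate of $\Sigma$ vanishes
identically. The graph of skew pairs among the $16$ lines $\ell'$ is connected.
Hence $\{w_\ell=0\}$ is a prime divisor. These divisors are distinct, because $T$
acts on $w_\ell/w_{\ell'}$ by a non-trivial character for $\ell\ne\ell'$.

As $X_\ell$ is factorial, $h$ generates $\Cl(X)$. The assertions on the cone $Z$
follow.
\end{proof}

\begin{lemma}\label{lem:tsquare}
For general $w\in p_0Z$, we have $w\times t^2w\ne0$.
\end{lemma}

\begin{proof}
Scale $t$ so that $t_\ell=1$. If the claim fails, then (H1) shows that
$(1+t)\psi\in\Sigma$ for all $\psi\in\Sigma$. Every point of the spinor variety
is then collinear with its image under $t$. A standard chart of the spinor
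variety consists of the skew-symmetric $5\times5$ matrices, and two of them are
collinear if and only if their difference has rank at most $2$. On this chart
$t$ acts linearly through roots, so $1-t$ is invertible. This is a
contradiction.
\end{proof}

Next, we recover the coordinates of \cite{Der}. Fix a sixer $\sigma$. After
scaling the coordinates of $Y$, $H$ and $Z$ by constants, we may use
\eqref{eq:Y} and (H2). Put
\[W:=\Bigl\{a\in\kb^6\Bigm|\sum a_iP_i=0\Bigr\}.\]
We regard $\Sym^2W$ as the $6$-dimensional space of symmetric matrices $\mu$ with
$\sum_j\mu_{ij}P_j=0$ for all $i$. Write $z=(\zeta_i,n_{ij},\nu_i)$ with
$n_{ij}=n_{ji}$, and let $Z_\sigma\subset Z$ be the open set where all $\zeta_i$
are non-zero.

\begin{lemma}\label{lem:chart}
There is an isomorphism $Z_\sigma\cong\Gm^6\times\Sym^2W$, $z\mapsto(\zeta,\mu)$,
with $\mu_{ij}=n_{ij}\zeta_i\zeta_j$ for $i\ne j$. For $\zeta=1$, its inverse is
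$z=(1,\mu_{ij},c_i(\mu))$ with quadratic forms $c_i$. The $21$ forms
$\mu_{ij},c_i$ are irreducible and pairwise non-proportional.
\end{lemma}

\begin{proof}
The equation $m\eta=0$ for all points of $zY$ says that
$\sum_j\mu_{ij}P_i\wedge P_j=0$ for all $i$. So there are unique diagonal entries
for which $\mu\in\Sym^2W$. Evaluating the $(i,j)$ component of
$m^\sharp=\eta\wedge\lambda$ at $x=P_j$ expresses $\nu_j$ as a quadratic form in
$\mu$ times a monomial in $\zeta^{\pm1}$. Hence our map is a closed immersion.
Both sides are integral of dimension $12$, so it is an isomorphism. The last
assertion follows from Proposition~\ref{prop:Z}.
\end{proof}

Thus $Z_\sigma\setminus\{\mu=0\}$ is a $T$-torsor over
$\PP^5_\sigma:=\PP(\Sym^2W)$, and $M$ is the complement of $21$ hypersurfaces in
$\PP^5_\sigma$.

\section{Secant lines}\label{sec:secants}

We continue to work over $\kb$. For $p,q\in Y$, let $F(p,q)\subset M$ be the
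subscheme defined by $zp\times zq=0$. We first compute it in the chart of a
sixer.

In the coordinates \eqref{eq:Y}, write $p=(\eta,x)$ and $q=(\eta',y)$, and put
$\tau_i:=\eta'_i/\eta_i$. Let $w_1,\dots,w_6\in W^*$ be the coordinate functions.
Any three of them form a basis. We view $w_iw_j\in\Sym^2W^*$ as the linear form
$\mu\mapsto\mu_{ij}$, and define
\begin{equation}\label{eq:phi}
\varphi_i:=w_i\sum_j\bigl(\tau_i\tau_j\,l_{ij}(x)+\tau_j^{-1}l_{ij}(y)\bigr)w_j
\ \in\Sym^2W^*.
\end{equation}
Let $L_\sigma\subset\PP^5_\sigma$ be the linear space
$\varphi_1=\dots=\varphi_6=0$.

\begin{lemma}\label{lem:quadric}
The subscheme of $\PP^5_\sigma$ defined by $zp\times zq=0$ is the zero scheme of
one quadratic form on $L_\sigma$.
\end{lemma}

\begin{proof}
Take $\zeta=1$, and write $zp+s\,zq=(\eta_s,m_s,\lambda_s)$ with a variable $s$.
We have to express that this point satisfies (H2) identically in $s$. Since
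$zp,zq\in H$, each equation is $s$ times an expression independent of $s$. The
$i$th component of $m_s\eta_s$ is $s\,\varphi_i(\mu)/\eta_i'$, so the first
equation defines $L_\sigma$.

We only use the case where $\eta,\eta'$ are independent, and assume this from now
on. On $L_\sigma$ we have $m_s\eta_s=0$, hence $\Pf(m_s)=0$ and
$m_s^\sharp\wedge\eta_s=0$. Write $m_s^\sharp-\eta_s\wedge\lambda_s=s\,\epsilon$.
Then $\epsilon\wedge\eta=\epsilon\wedge\eta'=0$. So
$\epsilon=e(\mu)\,\eta\wedge\eta'$ for a quadratic form $e$. Modulo $e$, we have
$0=m_sm_s^\sharp=\pm(m_s\lambda_s)\otimes\eta_s$, which gives the third equation.
\end{proof}

\begin{lemma}\label{lem:pencil}
For general $(p,q)$, the space $L_\sigma$ is a line, and the map
$(p,q)\mapsto L_\sigma$ is dominant to the Grassmannian of lines. If two general
pairs give the same line, then their vectors $\tau,\tilde\tau$ satisfy
$\tilde\tau_i=g(\tau_i)$ for some $g\in\PGL_2$ and all $i$.
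\end{lemma}

\begin{proof}
Consider the following open conditions on a $4$-dimensional subspace
$\Phi\subset\Sym^2W^*$:
\begin{enumerate}
\item[(a)] each $\Phi_i:=\Phi\cap w_iW^*$ has dimension one;
\item[(b)] the $\Phi_i$ span $\Phi$, so that
$R:=\ker(\bigoplus\Phi_i\to\Phi)$ has dimension two;
\item[(c)] the map $W\otimes R\to\bigoplus\Phi_i$,
$a\otimes\kappa\mapsto(a_i\kappa_i)$, is bijective.
\end{enumerate}

We first show that they can be satisfied. Put
\[N_1:=\langle w_1w_2,w_1w_3,w_2w_3\rangle,\qquad
N_2:=\langle w_4w_5,w_4w_6,w_5w_6\rangle.\]
If $\mu$ is annihilated by $N_1+N_2$, then
\[\sum_{i\le3}\mu_{ii}P_i^2=-\sum_{i\le3<j}\mu_{ij}P_iP_j=\sum_{j>3}\mu_{jj}P_j^2.\]
The six points are not on a conic, so all $\mu_{ii}$ vanish, and then $\mu=0$.
Hence $\Sym^2W^*=N_1\oplus N_2$.

Take $\Phi=\Pi_1\oplus\Pi_2$ with general planes $\Pi_j\subset N_j$. The elements
$w_1w_2\in N_1$ and $w_1^2\notin N_1$ span the quotient by $\Phi$, which gives (a)
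for $i=1$, and likewise for all $i$. The lines $\Phi_1,\Phi_2,\Phi_3$ in $\Pi_1$
are distinct, as are $\Phi_4,\Phi_5,\Phi_6$ in $\Pi_2$. So (b) holds, and $R$ has
a basis with supports $\{1,2,3\}$ and $\{4,5,6\}$. This gives (c).

Let $\mathcal E$ be the variety of triples $(\Phi,\kappa,\kappa')$, where $\Phi$
satisfies (a)--(c) and $\kappa,\kappa'$ is a basis of $R$ with all components
non-zero. It is irreducible of dimension $8+4=12$. Given such a triple, write
$\kappa_i=w_ir_i$ with $r_i\in W^*$, and put $\tau_i:=\kappa_i/\kappa'_i$.
Condition (c) says that $\kb^6=W\oplus\tau^{-1}W$. Therefore the maps
\[A_\pm\colon W\to\kb^3,\qquad a\mapsto\sum_j\tau_j^{\pm1}a_jP_j,\]
are bijective. Since $\sum w_ir_i=\sum\tau_i^{-1}w_ir_i=0$, the bilinear forms on
the left below are alternating. Hence there are unique $x,y\in\kb^3$ such that,
for all $a,a'\in W$,
\begin{align*}
\sum_ia'_i\,r_i(a)&=\det(A_+a',A_+a,x),\\
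\sum_i\tau_i^{-1}a'_i\,r_i(a)&=\det(A_-a',A_-a,y).
\end{align*}
It follows that
\[r_i(a)=\tau_i\det(P_i,A_+a,x)+\det(P_i,A_-a,y).\]
Indeed, as vectors in $\kb^6$, both sides have the same scalar products with $W$
and with $\tau^{-1}W$. Comparing with \eqref{eq:phi}, we get
$\kappa_i=\varphi_i(x,y,\tau)$.

So the map $(\Phi,\kappa,\kappa')\mapsto(x,y,\tau)$ is injective. Its target has
dimension $12$, so it is birational. As $L_\sigma$ is the zero set of $\Phi$,
this proves the first assertion. Two triples with the same $\Phi$ differ by a
change of basis of $R$, which proves the second.
\end{proof}

\begin{lemma}\label{lem:two}
For general $(p,q)$, the scheme $F(p,q)$ has length two, and it spans $L_\sigma$
for every sixer $\sigma$.
\end{lemma}

\begin{proof}
Let $\sigma'$ be the sixer of the conics $C_i$. The transition map
$\PP^5_\sigma\dashrightarrow\PP^5_{\sigma'}$ is given, up to constants, by
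$\mu'_{ij}=\mu_{ij}c_ic_j$. These quintics have no common factor, so a general
line is mapped to a curve of degree $5$. If the quadratic form in
Lemma~\ref{lem:quadric} vanished for general $(p,q)$, then the general line
$L_\sigma$ would be mapped into the line $L_{\sigma'}$. So the form is non-zero,
and defines a scheme $F_\sigma\subset L_\sigma$ of length two. We have to show that
$F_\sigma\subset M$.

A general line avoids the pairwise intersections of the $21$ hypersurfaces of
Lemma~\ref{lem:chart}. So all $F_\sigma$ come from the open set $Z^\circ\subset Z$
where at most one coordinate vanishes. This set is covered by the charts
$Z_\sigma\setminus\{\mu=0\}$. Hence the subscheme $zp\times zq=0$ of $Z^\circ$ is
a $T$-torsor over a finite scheme. Let $d_0$ be the length of its part in $M$, and
$d_\ell$ the length of its part supported on $z_\ell=0$. Then
\[d_0+\sum_{\ell\notin\sigma}d_\ell=2\]
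for each of the $72$ sixers. Summing gives $72d_0+56d=144$, where
$d=\sum d_\ell$. The only solution in non-negative integers is $d_0=2$, $d=0$.
\end{proof}

It remains to recover $(p,q)$ from $F(p,q)$. Put $u:=q/p\in\GG$. For a line
$\ell$, let $a_i+b_i$, $1\le i\le 5$, be the reducible members of the pencil
$|-K_S-\ell|$. Up to constants, their equations are $s-\alpha_is'$, where $s,s'$
is a basis of the pencil and the $\alpha_i$ are distinct. Hence
\begin{equation}\label{eq:pi}
\pi_i:=u_{a_i}u_{b_i}=\frac{s(q)-\alpha_is'(q)}{s(p)-\alpha_is'(p)}.
\end{equation}
Call $(p,q)$ \emph{separated} if $f(p)$ and $f(q)$ lie on no common conic of $S$.
Then \eqref{eq:pi} says that $\pi_i=h_0(\alpha_i)$ for some $h_0\in\PGL_2$.

\begin{lemma}\label{lem:moebius}
Let $(p,q)$ be general. Suppose that $g\in\PGL_2$, applied to all coordinates,
maps $u$ to $\tilde q/\tilde p$ for a separated pair $(\tilde p,\tilde q)$. Then
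$g$ preserves $\{0,\infty\}$.
\end{lemma}

\begin{proof}
Call $g$ \emph{bad} if it does not preserve $\{0,\infty\}$. The set of pairs
for which the lemma fails is constructible. Fix $f(p)$ and $f(q)$ on no common
conic, so that $u$ ranges over a coset of $T$. It suffices to prove the claim for
general $u$ in this coset. Fix a line $\ell$. Since the claim is unchanged by
scaling $u$, we may keep the $\pi_i$ fixed. Then $u$ ranges over a coset of the
kernel $T_1$ of the character $-K_S-\ell$. This character and the five $a_i$ are
independent. So the five numbers $\delta_i:=u_{a_i}+u_{b_i}$ range over a dense
subset of $\Aff^5$.

Let $g(v)=(Av+B)/(Cv+D)$ be bad and satisfy the hypothesis. By \eqref{eq:pi} for
both pairs, there is $g'\in\PGL_2$ with $g(u_{a_i})g(u_{b_i})=g'(\pi_i)$, that is,
\begin{equation}\label{eq:delta}
A^2\pi_i+AB\delta_i+B^2=g'(\pi_i)\,(C^2\pi_i+CD\delta_i+D^2).
\end{equation}
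The pairs $(g,g')$, modulo $(g,g')\sim(cg,c^2g')$, form a family of dimension $5$.
For a given pair, \eqref{eq:delta} has at most one solution $\delta_i$, unless
$AC\pi_i=BD$. As $g$ is bad, $(AC,BD)\ne(0,0)$. So the exception occurs for at
most one $i$, and only for $g$ in a hypersurface. The solutions $(\delta,g,g')$
therefore form a family of dimension at most $5$. For general $u$, it follows
that only finitely many bad $g$, up to scalar factors, satisfy \eqref{eq:delta}.

Let $\chi\colon\Gm\to T_1$ be the cocharacter given by intersection with
$-K_S-\ell$. It fixes the $u_{a_i}$ and $u_{b_i}$, and hence this finite set.
Suppose that the claim fails for general $u$. Then a single bad $g$ satisfies the
hypothesis for $\chi(c)u$ for infinitely many $c$.

Take a line $\ell'$ skew to $\ell$, with pairs $a'_i+b'_i$ and parameters
$\alpha'_i$. The two conic classes have intersection number one. So we may assume
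that $\chi$ has weight $0$ on $a_i'$ and weight $1$ on $b_i'$. By \eqref{eq:pi},
the five points
\[\bigl(\alpha'_i,\ g(u_{a'_i})\,g(c\,u_{b'_i})\bigr)\in\PP^1\times\PP^1\]
lie on a curve of bidegree $(1,1)$, for infinitely many and hence for all $c$. One
of $g(0),g(\infty)$ is finite and non-zero. Letting $c$ tend to $0$ or $\infty$
and applying $g^{-1}$, we see that the points $(\alpha_i',u_{a_i'})$ lie on such a
curve. But the five lines $a'_i$ are skew, so $(u_{a'_i})$ is a general vector up
to scaling. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:secants}]
By Lemma~\ref{lem:two}, $F$ defines a rational map from $\Pairs$ to the Hilbert
scheme of two points of $M$. It is defined over $k$, because the equation
$zp\times zq=0$ is.

Suppose that two general pairs $(p,q)$ and $(\tilde p,\tilde q)$ have the same
image. They give the same line $L_\sigma$ for every $\sigma$. By
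Lemma~\ref{lem:pencil}, there is $g_\sigma\in\PGL_2$ with
$\tilde u_\ell=g_\sigma(u_\ell)$ for $\ell\in\sigma$. The $u_\ell$ are distinct,
so $g_\sigma=g_{\sigma'}$ if $\sigma$ and $\sigma'$ share three lines. Hence
$g_\sigma$ is independent of $\sigma$. By Lemma~\ref{lem:moebius}, we may assume
that $\tilde u=u$, after scaling $\tilde q$ and possibly exchanging $\tilde p$
and $\tilde q$.

The pole and the zero of the function $h_0$ given by \eqref{eq:pi} determine the
conics of each pencil through $f(p)$ and $f(q)$, and hence these two points. So
$\tilde p=tp$ for some $t\in T$, and then $\tilde q=tq$.

Thus our map is generically injective. Source and target are irreducible of
dimension $10$, so it is birational. In particular $F(p,q)$ is reduced for
general $(p,q)$.
\end{proof}

\section{The Hasse principle for rescalings}\label{sec:hasse}

Assume that $\TT(k)\ne\emptyset$. By Lemma~\ref{lem:dense}, we can choose $p_0$ in
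Lemma~\ref{lem:node} to be rational. We identify $Z$ with $p_0Z\subset H$ and put
\[I:=\{(w,r)\in X\times B\mid w\in Q_r\}.\]
This is a bundle of $8$-dimensional quadrics over $X$, so $\dim I=19$. The
projection $I\to B$ is defined over $k$ and $T$-equivariant. Its fibres are
$X_r=X\cap Q_r$.

\begin{proposition}\label{prop:fibres}
The geometric generic fibre of $I\to B$ is $(\PP^1)^3$ or the variety of complete
flags in $\PP^2$. The fibre over each point of codimension one is geometrically
irreducible and generically smooth of dimension $3$.
\end{proposition}

\begin{proof}
We work over $\kb$.

\emph{Step 1: equations.} By (H1) for $J^*$, the set of $r$ collinear with $tr$
has codimension $5$, and we ignore it. Apply (H3) to $r$ and $r'=tr$. For
$w\in V_r$, write $w=(a,\xi,b)$ and $tw=(a',\xi',b')$. By Lemma~\ref{lem:node}
and \eqref{eq:peirce}, the subscheme $X_r\subset Q_r$ is defined by
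\begin{equation}\label{eq:fibre}
b=b'=0,\qquad\bar\xi\xi'=0.
\end{equation}
Put $o':=t^{-1}o\in V_r$. The first two equations say that $w$ is orthogonal to
$o$ and $o'$. Let $D_0$ be the set of $r$ with $b_r(o,o')=0$.

For $r\in D_0$ we have $[o']\in X$. Either $[o']$ is fixed by $t$, and so is one
of the $27$ coordinate points, or $Q_r$ contains the line through $[o']$ and
$[to']$. By (H3), $\dim D_0\le11+4=15$, and on any divisorial component of $D_0$
the map $r\mapsto[o']\in X$ is dominant.

\emph{Step 2: the general fibre.} Let $r\notin D_0$. The space
$U:=\langle o,o'\rangle^\perp$ is non-degenerate, and $\xi$ and $\xi'$ are
similitudes $U\to\Oct$. Let $Q\subset\PP(\Oct)$ be the $6$-dimensional quadric.
Then $X_r$ is the intersection in $Q\times Q$ of the graph $\Gamma$ of an
automorphism with the triality incidence variety
\[\mathcal F:=\{\bar\xi\xi'=0\}.\]
The latter is a bundle of linear spaces $\PP^3$ over each factor.

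The fibres of $\mathcal F$ over a line sweep out a linear section of $Q$ of
codimension two, once. So $\mathcal F$ has intersection number $1$ with
$\PP^2\times\PP^1$ and with $\PP^1\times\PP^2$. Its intersection number with
$\PP^3\times\PP^0$ is $1$ for one family of $\PP^3$'s in $Q$ and $0$ for the
other, and similarly for $\PP^0\times\PP^3$. The part of $\Gamma$ over a $\PP^3$
has class $\sum_i[\PP^i\times\PP^{3-i}]$. Therefore, on $\Gamma\cong Q$,
\begin{equation}\label{eq:class}
\mathcal F\cdot\Gamma=e[\Pi]+e'[\Pi'],\qquad e,e'\ge2,\quad e+e'=6,
\end{equation}
where $\Pi,\Pi'$ are $\PP^3$'s of the two families. In particular $I\to B$ is
surjective.

The singular locus of $I$ has dimension at most $8$. So the general $X_r$ is
smooth of dimension $3$ and degree $6$. The canonical bundle of $\mathcal F$ is
$\mathcal O(-4,-4)$, so its normal bundle has determinant $\mathcal O(2,2)$.
Adjunction gives $K_{X_r}=-2h$. Thus every component of $X_r$ is a Del Pezzo
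threefold, of degree at least $3$. It is not a cubic hypersurface, because $X_r$
is an intersection of quadrics. Hence $X_r$ is connected, and the classification
of Del Pezzo threefolds \cite[Section~3.3]{IP} gives the first assertion.

\emph{Step 3: vertical divisors.} We use the following observation. Let
$\beta\colon\Omega\to B$ be dominant, with $\Omega$ normal. Suppose that the
geometric generic fibre is integral with only constant units, and that every
class in $\Cl(\Omega)$ which is trivial on it comes from $B$. Then a prime divisor
$E$ dominating a prime divisor $D\subset B$ is of the form $\beta^*D'$ for a
divisor $D'$. Comparing coefficients shows that $E$ is the only prime divisor
dominating $D$, and that it has multiplicity one in $\beta^*D$.

This applies to $I$, since $\Cl(I)$ is generated by $h$ and $\Pic(B)$ by
Proposition~\ref{prop:Z}. Hence the fibre $X_D$ over the generic point of $D$ is
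irreducible and generically reduced of dimension $3$. We have to show that it is
geometrically irreducible.

The observation also applies to the variety $\Omega\subset X\times X$ of
non-collinear pairs, with $\beta(w,w')=[w\times w']$. To see this, note that
$\Cl(\Omega)$ is generated by $(h,0)$ and $(h,h)$, and that the second class comes
from $B$. The fibre of $\beta$ is the complement of $\{b_r=0\}$ in
$X_r\times X_r$.

For generic $r$, no surface in $X_r$ is orthogonal to all of $X_r$. Otherwise
$X_r$ would lie in a $\PP^4$, which is impossible for a threefold of degree $6$
cut out by quadrics. So $\{b_r=0\}$ is a divisor whose components have classes
$(d_i,d_i')$ with $d_i,d'_i\ne0$. On both threefolds of Step~2, the effective
classes are the non-negative combinations of a basis whose sum is $h$. Hence the
$d_i$ are linearly independent, and so are the $d_i'$. It follows that the
geometric generic fibre of $\beta$ has only constant units, and that no non-zero
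multiple of $(h,0)$ is trivial on it.

\emph{Step 4: divisors outside $D_0$.} Let $X_1,\dots,X_N$ be the geometric
components of $X_D$, and suppose that $N\ge2$. They are conjugate and have
multiplicity one. By Step~3 for $\Omega$, the pairs $(i,j)$ for which $X_i$ is not
orthogonal to $X_j$ form at most one Galois orbit.

If $X_1$ is not totally isotropic, then $X_1$ is therefore orthogonal to $X_2$.
Both are non-linear, so both span subspaces of dimension at least $5$ in the
non-degenerate $8$-dimensional space $U$. This is impossible.

Otherwise all $X_i$ are $\PP^3$'s, and no two distinct ones are orthogonal. The
Galois group is then $2$-transitive on them. By \eqref{eq:class}, each of the two
families contains at least two $X_i$. This partition is preserved by the Galois
group, a contradiction.

\emph{Step 5: divisors in $D_0$.} It suffices to show that the rational point
$[o']$ of $X_D$ is smooth. By Step~1, it is a generic point of $X$. We have
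$o'=(a_0,\xi_0,0)$ with $\xi_0\ne0$ isotropic, and $to'=(1,0,0)$. Linearizing
\eqref{eq:fibre} at $o'$, a tangent vector $v$ to the cone over $X_D$ satisfies
\[b=0,\qquad b'=0,\qquad\bar\xi_0\xi'=0.\]
The last two equations say that $tv$ lies in the $5$-dimensional maximal isotropic
subspace $\{v'\in V_{tr}\mid o'\times v'=0\}$. The first says that $tv$ is
orthogonal to $to=t^2o'$. By Lemma~\ref{lem:tsquare}, this vector is not in that
subspace, and so it is not orthogonal to it. Hence $v$ lies in a space of
dimension $4$, as required.
\end{proof}

The next lemma is a standard form of the fibration method \cite{CTSSD,Sko}. We
include the short proof.

\begin{lemma}\label{lem:fibration}
Let $K$ be a number field, and let $\beta\colon I\to\Aff^n_K$ be a smooth morphism
with rationally connected generic fibre. Suppose that the fibres are
geometrically integral outside a closed subset of codimension at least two, and
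that the fibres over the $K$-points of a dense open set satisfy the Hasse
principle and weak approximation. Then $I$ satisfies both.
\end{lemma}

\begin{proof}
Assume that $I$ has points everywhere locally, and let local points be given at
finitely many places. Choose a general $r\in\Aff^n(K)$ close to their images. The
fibre over $r$ has local points close to the given ones, and it lacks local points
at only finitely many places. Choose a general $r'\in\Aff^n(K)$ whose fibre has
points at those places. Restricting to the line through $r$ and $r'$, we may
assume that $n=1$ and that all fibres are geometrically integral.

By the Lang--Weil estimates and Hensel's lemma, for $v$ outside a finite set
$\Sigma'$ of places, the fibre over each $v$-integral point has a $K_v$-point. We
may assume that local points are given exactly at $\Sigma'$. By \cite{GHS},
$\beta$ has a rational section over a finite extension of $K$. Choose
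$v_0\notin\Sigma'$ totally split in this extension. Strong approximation away
from $v_0$ gives a general point of $\Aff^1(K)$ which is close to the given images
at $\Sigma'$ and integral outside $\Sigma'\cup\{v_0\}$. Its fibre has points
everywhere locally, and hence contains the desired rational point.
\end{proof}

\begin{theorem}\label{thm:hasse}
Let $K\supset k$ be a number field and $c\in H^1(K,T)$. The smooth locus of the
twist $Z_c$ satisfies the Hasse principle and weak approximation.
\end{theorem}

\begin{proof}
Since $Z_c$ is birational to $X_c\times\Gm$, it suffices to treat $X_c$. Suppose
that it has smooth points over all completions. These are Zariski dense. So a
general $w\in X_c(K_v)$ lifts to the point $(w,[w\times w'])$ of $I_c(K_v)$, for a
general $w'\in X_c(K_v)$. It is therefore enough to approximate on $I_c$.

Projective homogeneous spaces of connected linear groups satisfy the Hasse
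principle \cite{Har}. If they have a rational point, they contain an affine space
as a dense open cell. This applies to $B_c$, and by
Proposition~\ref{prop:fibres} to the general fibres of $I_c\to B_c$. By the same
proposition, Lemma~\ref{lem:fibration} applies to the smooth locus of
$I_c\to B_c$ over an open cell.
\end{proof}

\section{Weak approximation}\label{sec:approximation}

Let $k$ be a number field and $\TT(k)\ne\emptyset$. We say that a smooth variety
$V$ satisfies (BM) if $V(k)$ is dense in the subset of $\prod_vV(k_v)$ orthogonal
to the unramified Brauer group $\Brnr(V)$. For rationally connected varieties this
is a birational invariant. We use the following results.
\begin{enumerate}
\item[(D1)] Let $V'\to V$ be a torsor under a torus or under $\ZZ/2$, with $V'$
rationally connected. If all twists of $V'$ satisfy (BM), so does $V$. This is
due to Harpaz and Wittenberg; see \cite[Corollaire~2.2]{HW20} for tori and
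\cite[Section~3]{HW24} for finite supersolvable groups.
\item[(D2)] Principal homogeneous spaces of tori satisfy (BM)
\cite[Section~8]{San}.
\item[(D3)] The unramified Brauer group of a universal torsor over a smooth
projective geometrically rational variety comes from $\Br(k)$
\cite[Th\'eor\`eme~2.1.2]{CTS87}.
\item[(D4)] Every point of $S(\Ad)^{\Br}$ lifts to an adelic point of some
universal torsor \cite[Section~3]{CTS87}.
\end{enumerate}

\begin{proposition}\label{prop:BM}
The variety $\Sym^2M$ satisfies \textup{(BM)} on its smooth locus. For every
rational map $\rho\colon\Sym^2M\dashrightarrow S$, so does the pull-back
$\VV:=\rho^*\TT$, taken over a smooth dense open set on which $\rho$ is defined.
\end{proposition}

\begin{proof}
We apply (D1) twice; all varieties involved are geometrically rational. First pull
$\VV$ back along the double cover $M\times M\to\Sym^2M$. The twists of this cover
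are the Weil restrictions $R_{K/k}M$ for quadratic \'etale algebras $K$. Then pull
back along the torsor $R_{K/k}Z^\times\to R_{K/k}M$ under $R_{K/k}T$. Its twists
are dense open subsets of
\[\mathcal R:=R_{K/k}(Z_c^{\mathrm{sm}}),\qquad c\in H^1(K,T).\]
By Theorem~\ref{thm:hasse}, $\mathcal R$ satisfies the Hasse principle and weak
approximation. The same two descents, applied to $\Sym^2M$ itself, give the first
assertion.

The rational map $\mathcal R\dashrightarrow S$ induced by $\rho$ is defined on an
open set $\mathcal R^\circ$ whose complement has codimension at least two. By
Proposition~\ref{prop:Z}, $\mathcal R^\circ_\kb$ has only constant units and
trivial Picard group. The Hochschild--Serre spectral sequence gives
$H^1(\mathcal R^\circ,T)=H^1(k,T)$. So the pull-back of $\VV$ is birational to
$\mathcal R\times E$ for a principal homogeneous space $E$ of $T$. By (D2), this
product satisfies (BM).
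\end{proof}

By Theorem~\ref{thm:secants}, there is a rational map
$\omega\colon\Sym^2M\dashrightarrow S$ over $k$ with
\[\omega(F(p,q))=f(p)\circ f(q).\]

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:dense}, there is $p_1\in Y(k)$ such that, for general $q$, the
scheme $F(p_1,q)$ consists of two points and this formula holds for $(p_1,q)$. Let
$\rho$ be $\omega$ followed by the birational involution $x\mapsto f(p_1)\circ x$
of $S$. Then $\rho(F(p_1,q))=f(q)$. So
\[q\longmapsto(F(p_1,q),q)\]
is a section of the projection $\VV=\rho^*\TT\to\TT$ over a dense open set
$\TT^\circ$.

Let $(q_v)\in\prod_v\TT(k_v)$. After a small perturbation, all $q_v$ lie in
$\TT^\circ$. By (D3) and functoriality, their images in $\VV$ are orthogonal to
$\Brnr(\VV)$. By Proposition~\ref{prop:BM}, they can be approximated by a point of
$\VV(k)$. Its projection to $\TT$ approximates $(q_v)$.
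\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(1) The map $\theta$ is locally constant, so the condition is necessary. Conversely,
suppose that $\theta(y)=\theta(x)$ with $y\in S(\Ad)$ and $x\in S(k)$. Then $y$ lifts
to the twist of $\TT$ which has a rational point over $x$, and we apply
Theorem~\ref{thm:main} to this twist.

(2) The set $A:=\theta(S(k))$ is finite and contains $0$. By Lemma~\ref{lem:dense},
applied to the twists of $\TT$, each of its elements is attained on a Zariski dense
set. By \eqref{eq:third}, $A$ is stable under $(a,a')\mapsto\kappa_0-a-a'$. Hence it
contains $\kappa_0$ and is stable under addition, so it is a group.

Let $y\in S(\Ad)^{\Br}$. By (D4), it lifts to a twist $\TT'$ of $\TT$. Twisting by
$T$ does not change $\Pairs$, so we have a dominant rational map
$\TT'\times\TT'\dashrightarrow\Sym^2M$. Choose general pairs
$(p_v,q_v)\in\TT'(k_v)^2$. By (D3) for $S\times S$, their images are orthogonal to
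$\Brnr(\Sym^2M)$. Use Proposition~\ref{prop:BM} to approximate these images by a
rational point, at all places where $\theta_v$ is not identically zero. Its image
under $\omega$ is a point $x\in S(k)$ close to $f(p_v)\circ f(q_v)$ at those places.
By \eqref{eq:third}, $\theta(x)=\kappa_0-2\theta(y)$. Hence $2\theta(y)\in A$.

(3) Let $y\in S(\Ad)^{\Br}$. Choose an odd integer $N$ which kills $\theta_v(y_v)$
for all $v\notin\Sigma_2$. By (2), there is $x\in S(k)$ with
$\theta(x)=(N+1)\theta(y)$. Replace the components of $y$ at $\Sigma_2$ by $x$, and
apply (1).
\end{proof}

\end{document}
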